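\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
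\newcommand{\sF}{\mathsf{F}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\pt}{\mathsf{p}}
\newcommand{\vir}{\mathsf{vir}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\tq}{\tilde{q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fock}{Fock}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\title{Multiple cover formulas for quotients of $K3\times E$,\\ genus two curves, and Siegel modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a finite group $G$, not necessarily cyclic, act symplectically on a K3 surface $S$ and by translations on an elliptic curve $E$. We compute the reduced rank $1$ Donaldson-Thomas invariants of $(S\times E)/G$ in all curve classes which are non-zero in the K3 direction. There are three results:
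(i) A multiple cover formula valid for every such $G$, which for the trivial group is Oberdieck's formula for $S\times E$.
(ii) The terms of the formula are Fourier coefficients of holomorphic Siegel modular forms divided by the Igusa cusp form.
(iii) For the elliptic model with $G=(\BZ/2)^2$, a closed formula for the partition function in terms of four theta constants.
\end{abstract}

\section{Introduction}
\subsection{Overview}
Let $S$ be a projective K3 surface and $E$ an elliptic curve. Oberdieck \cite[Sec.~1.3]{Ob} proved that for every effective class $\beta$ on $S$,
\begin{equation}\label{Ob}
\DT^{S\times E}_{m,(\beta,n)}=(-1)^{m+1}\sum_{r|(\beta,m)}\frac1r\left[\frac1{\chi_{10}}\right]_{q^{\beta^2/2r^2}\,p^{m/r}\,\tq^{\,n-1}}.
\end{equation}
Here $\chi_{10}=q\tq\,(p-2+p^{-1})+\dots$ is the Igusa cusp form on the Siegel space $\BH_2$. We write
\[
\Omega=\begin{pmatrix}\tau&z\\ z&\sigma\end{pmatrix},\qquad (q,p,\tq)=(e^{2\pi i\tau},e^{2\pi iz},e^{2\pi i\sigma}),
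\]
and take Fourier coefficients in the region $|q|,|\tq|\ll|p|<1$. The primitive case of \eqref{Ob} was conjectured in \cite{OP} and proven in \cite{OPix,OS}.

We extend \eqref{Ob} to all threefolds
\[ X=(S\times E)/G, \]
where $G$ is a finite group acting faithfully and symplectically on $S$, and faithfully by translations on $E$. These are exactly the threefolds with $K_X\cong\CO_X$ and $b_1(X)\neq0$ which have a product $K3\times E$ as a finite \'etale cover. By \cite{Nik}, the group is cyclic of order at most $8$ or is one of
\[ (\BZ/2)^2,\quad \BZ/2\times\BZ/4,\quad \BZ/2\times\BZ/6,\quad (\BZ/3)^2,\quad (\BZ/4)^2. \]

For cyclic $G$ the threefold is called a CHL model. Bryan and Oberdieck \cite{BO} conjectured formulas for the elliptic CHL models and for those of order two, and proved base cases. They asked whether the remaining deformation classes are also governed by Siegel modular forms, and what happens for the non-cyclic groups \cite[Sec.~0.8]{BO}. Our formula covers all thirteen groups and all deformation classes. The non-cyclic case is the main difficulty. There the K3 fibration $X\to E/G$ has monodromy along every non-separating simple loop, so the degeneration to $S\times\p^1$ used in \cite{BO,Ob} is not available.

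\subsection{The invariants}
Let $\Hilb_m(X,(\gamma,n))$ parametrize the curves $Z\subset X$ with $\chi(\CO_Z)=m$ whose preimage in $S\times E$ has class $|G|\gamma+n[E]$. Here $\gamma\in\mathrm{NS}(S)^G_\BQ$. We fix an invariant ample class $D$ and assume throughout that $D\cdot\gamma>0$. The symplectic form yields a reduced virtual class of dimension $1$ \cite{KL}. Let $\omega$ be the point class of $E/G$, and let $\tau_0$ denote the insertion defined by $\ch_2$ of the universal subscheme. We set
\[
\DT^X_{m,(\gamma,n)}=\frac1{D\cdot\gamma}\int_{[\Hilb_m(X,(\gamma,n))]^{\vir}}\tau_0(\omega D).
\]
For trivial $G$ this is the invariant in \eqref{Ob}, see \cite[Sec.~6.2]{Ob}. Our normalization is $|G|$ times that of \cite{BO}.

\subsection{The modular forms}\label{sec:forms}
\subsubsection{The lattice}
Choose a presentation $E=\BC^*/\varrho^{N\BZ}$ with $|\varrho|<1$ and $G=H\times\langle g\rangle$, such that $H=\mu_M$ and $g$ multiply the coordinate $x$ of $\BC^*$ by roots of unity and by $\varrho$ respectively. If $G$ is cyclic one can take $M=1$.

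Let $\Lambda$ be the $H$-equivariant topological $K$-theory of $S$, with the Euler pairing $(a,b)=\chi(a,b)^H$. By the McKay correspondence \cite{BKR} this is the Mukai lattice of the minimal resolution $S'$ of $S/H$, with signature $(20,4)$. It is even and unimodular. It carries the commuting isometries $g=g_*$ and $\varphi$, the tensor product with the character $\BC x$ of $H$.

Let $G'=\langle\varphi,g\rangle$, and write $\bar a$ for the $G'$-average of $a\in\Lambda$. Forgetting the linearization and taking the Mukai vector identifies $\Lambda_\BQ^{G'}$ with $H^*(S,\BQ)^G$, where the pairing becomes $\frac1M\int_Sa^\vee b$. The orthogonal complement $W\subset\Lambda_\BQ$ of the invariants is positive definite and consists of algebraic classes. Its dimension is the even number
\[ d=24-\dim H^*(S,\BQ)^G. \]

\subsubsection{Genus two curves}
Consider the planar graph with two vertices and three edges $\ell_0,\ell_1,\ell_2$, oriented from the first vertex to the second. Thicken it to a pair of pants $\Sigma$, and let $C$ be the double of $\Sigma$. The meridians $A_i$ of the edges $\ell_i$ and the cycles $B_i=\ell_i-\ell_0$, for $i=1,2$, form a symplectic basis. This defines a period map $\CT\to\BH_2$ on the Teichm\"uller space of $C$.

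Fix $r\geq1$ and put $k=\varphi^r$. A rational representation $U$ of $G'$ defines a local system on $\Sigma$, with parallel transport $1,k,g$ along $\ell_0,\ell_1,\ell_2$. We pull it back by the folding map $C\to\Sigma$. Then
\[ H_1(C,U)=\sA(U)\oplus H_1(\Sigma,U), \]
where $\sA(U)$ is spanned by the $A_i\otimes U$, and $H_1(\Sigma,U)$ consists of the cycles
\begin{equation}\label{closed}
c(v,u)=v\,\ell_2-u\,\ell_1-(v-u)\,\ell_0,\qquad (1-g)v=(1-k)u.
\end{equation}
Suppose $U$ has an invariant non-degenerate symmetric form. Then $\sA(U)$ is Lagrangian for the intersection pairing. For a cycle $c$ let $\omega_c$ be the holomorphic $U_\BC$-valued $1$-form with $\int_\alpha\omega_c=\alpha\cdot c$ for all $\alpha\in\sA(U)$, and put
\[ \Pi(c)=\int_c\omega_c. \]
For the trivial representation this is the quadratic form $\Omega$. In general it is a Prym period.

\subsubsection{Theta series}
For a unitary character $\xi$ of $H_1(\Sigma,\BZ)$ let $\theta[\xi]=\sum_c\xi(c)e^{\pi i\Pi(c)}$. This is the theta constant of $\xi$ for the spin structure whose quadratic form vanishes on the $A_i$ and $B_i$. A cyclic quotient $\BZ/j$ of $G'$ defines a possibly disconnected cover $\pi:\widehat C\to C$. Let $\mathfrak s$ be the quadratic form of the pulled back spin structure, and set
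\begin{equation}\label{kappa}
\widehat\theta[\xi]=\sum_{c\in H_1(\pi^{-1}\Sigma,\BZ)}(-1)^{\mathfrak s(c)}\xi(\pi_*c)\,e^{\pi i\Pi(c)},
\qquad
\kappa(\BQ[\BZ/j])=\frac{\prod_\lambda\theta[\xi\lambda]}{\widehat\theta[\xi]},
\end{equation}
where $\lambda$ runs over the characters of $\BZ/j$. Since $\pi_*\CO_{\widehat C}=\bigoplus\lambda$, numerator and denominator have the same divisor on the Jacobian of $C$. The ratio is a nowhere vanishing holomorphic function on $\CT$, and it does not depend on $\xi$ (see also Lemma~\ref{sewing}). The representations $\BQ[\BZ/j]$ form a basis of the Grothendieck group of rational representations of $G'$. We extend $\kappa$ multiplicatively.

For $\bar v,\bar u\in H^*(S,\BQ)^G$ define
\begin{equation}\label{F}
\sF_r(\bar v,\bar u)=\kappa(W)\sum_{(v,u)}(-1)^{s_r(v,u)}\,e^{\pi i\,\Pi(c(v-\bar v,\,u-\bar u))},
\qquad s_r(v,u)=\sum_{j=1}^r(v-u,\varphi^ju).
\end{equation}
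The sum runs over all $v,u\in\Lambda$ with averages $\bar v,\bar u$ which satisfy \eqref{closed}. It depends only on $r$ modulo $2M$ and on $\bar v,\bar u$ modulo $2\Lambda^{G'}$, so only finitely many functions occur.

\begin{thm}\label{thm:modular}
Each $\sF_r(\bar v,\bar u)$ descends from $\CT$ to a holomorphic Siegel modular form of weight $d/2$ for a congruence subgroup of $\mathrm{Sp}_4(\BZ)$.
\end{thm}

\subsection{Multiple cover formula}
The following is our main result.

\begin{thm}\label{thm:main}
Let $\bar v=(1,0,1-n)$ and $\bar w=(0,M\gamma,Mm)$. Then
\[
\DT^X_{m,(\gamma,n)}=-\sum_{r\geq1}\frac1r\left[\frac{\sF_r(\bar v,\bar w/r)}{\chi_{10}}\right]_{q^{M\gamma^2/2r^2}\,p^{m/r}\,\tq^{\,(n-1)/M}}.
\]
\end{thm}

The sum is finite, because $\bar w/r$ must be the average of an integral class.

\begin{rmk}
Let $G$ be cyclic and take $M=1$. Then $v=\bar v$ and $u=(0,\beta,m/r)$ with $\bar\beta=\gamma/r$, and the sign is $(-1)^m$. The formula becomes
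\[
\DT^X_{m,(\gamma,n)}=(-1)^{m+1}\sum_{r|m}\frac1r\left[\frac{\sF_{\gamma/r}}{\chi_{10}}\right]_{q^{\gamma^2/2r^2}p^{m/r}\tq^{\,n-1}},
\qquad
\sF_\gamma=\kappa(W)\sum_{\bar\beta=\gamma}e^{\pi i\Pi((\beta-\gamma)B_1)}.
\]
For trivial $G$ this is \eqref{Ob}. When $M>1$ a new feature appears: the local system, and hence the modular form, changes with the degree $r$ of the cover.
\end{rmk}

\subsection{A non-cyclic example}
Let $S$ be the elliptic K3 surface $y^2=x(x-a)(x-b)$, for very general binary quartics $a,b$. It has twelve fibers of type $I_2$ and four sections $\sigma_0,\dots,\sigma_3$. The sections form a group $G=(\BZ/2)^2$ which acts by translation. Let $F$ be the fiber class and
\[ \gamma_h=\tfrac14(\sigma_0+\sigma_1+\sigma_2+\sigma_3+hF). \]
We use the theta constants $\theta_{a_1a_2b_1b_2}=\sum_{\nu\in\BZ^2+a/2}e^{\pi i(\nu^t\Omega\nu+\nu\cdot b)}$.

\begin{thm}\label{thm:example}
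For $X=(S\times E)/(\BZ/2)^2$ as above,
\[
\sum_{h,n\geq0}\sum_{m\in\BZ}\DT^X_{m,(\gamma_h,n)}\,q^{\frac{h-1}2}\,\tq^{\,\frac{n-1}2}(-p)^m
=-\frac{64}{(\theta_{0000}\,\theta_{0011}\,\theta_{1100}\,\theta_{1111})^2}.
\]
In particular the invariants are symmetric in $h$ and $n$.
\end{thm}

\subsection{Earlier work}
The geometric starting point is Oberdieck's analysis of the cap \cite[Sec.~4]{Ob}, which rests on the second cosection of Pandharipande and Thomas \cite{PT}. Cosection arguments of this kind were recently applied to the Gromov-Witten multiple cover conjecture for surfaces in \cite{OP2}. We carry the analysis over to an orbifold and then evaluate the resulting integrals. The primitive case of \eqref{Ob} is used as an input.

The evaluation takes place in Joyce's vertex algebra \cite{Joy}; see also \cite{BLM}. Harvey and Moore \cite{HM} predicted that Nakajima's operators on a K3 surface belong to a Lie algebra of string states, and related actions were constructed by DeHority \cite{DeH}. A Wick-type formula for the rubber invariants of $S\times\p^1$ was conjectured in \cite{OP,vIOP}. The idea that CHL counts are twisted genus two partition functions comes from physics, where it was worked out for order two in \cite{DG,FKN}.

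\subsection{Open questions}
We do not treat the classes with $\gamma=0$ or sheaves of higher rank, and we do not determine the level in Theorem~\ref{thm:modular}. Nor do we compare our forms with the Borcherds products of \cite{BO}. Theorem~\ref{thm:example} suggests looking for product formulas for the elliptic models of the other four non-cyclic groups.

\subsection{Plan of the paper}
Section~\ref{sec:states} recalls the Lie algebra of physical states. Section~\ref{sec:sheaves} identifies some of its root spaces with the cohomology of the fixed loci $(S^{[n]})^H$. In Section~\ref{sec:cap} we write $\DT^X$ as a sum of traces on these root spaces. The traces are computed in Section~\ref{sec:trace}, which proves Theorem~\ref{thm:main}. Section~\ref{sec:rest} contains the proofs of Theorems~\ref{thm:modular} and~\ref{thm:example}.

\section{Physical states}\label{sec:states}
\subsection{Definitions}
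Let $f\in\Lambda$ be the class of a free $H$-orbit, so that $(f,a)$ is the rank of $a$. Choose a bimultiplicative sign $\eps$ on $\Lambda$ with
\[ \eps(a,a)=(-1)^{(a,a)/2},\qquad \eps(f,-)=1. \]
Let $V=\bigoplus_aV_a$ be the associated lattice vertex algebra, with translation operator $T$. The quotient $V/TV$ is a Lie algebra under $[a,b]=a_{(0)}b$.

Let $\tV$ be the tensor product of $V$ with the Heisenberg vertex algebra on two isotropic vectors $y,y'$ with $(y,y')=1$. Its Virasoro operators $L_j$ have central charge $26$. Elements of $\sum_{j\geq1}L_{-j}\tV$ are called spurious. Let $P\subset\tV$ be the space of primary vectors of weight $1$. The product $a_{(1)}b$ defines an invariant pairing $(a,b)$ between $P_\alpha$ and $P_{-\alpha}$, whose radical consists of spurious vectors. The quotient $\Fg=\bigoplus\Fg_\alpha$ of $P$ by the radical is the Lie algebra of physical states \cite{Bor}.

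An isometry $k$ of $\Lambda$ acts on $V$ and $\tV$ by $e^a\mapsto e^{ka}$ and $\mu_j\mapsto(k\mu)_j$, fixing $y,y'$. This action commutes with the $L_j$, and it preserves products up to signs which depend only on the $\Lambda$-degrees. The isometry $-1$ acts by an automorphism $\vartheta$.

For $\mu\in\Lambda_\BC\oplus\langle y,y'\rangle$ orthogonal to $f$, the DDF operators $\sD_j(\mu)=(\mu_{-1}e^{jf})_{(0)}$ satisfy
\[ [\sD_j(\mu),\sD_l(\nu)]=j\,\delta_{j+l,0}\,(\mu,\nu)\,f_0. \]
We use two classical results. They are usually stated for real Lorentzian momenta, and we reduce to that case by a complex orthogonal transformation.

\begin{itemize}
\item[(A)] \emph{The no-ghost theorem} \cite{GT}. Let $(f,v)=\pm1$, and let $\alpha\in v+\BZ f$ have square $2$. The states $\prod_i\sD_{\mp j_i}(\mu_i)e^\alpha$ with $j_i>0$ identify $\Fg_v$ with the part of level $1-(v,v)/2$ in the Fock space of the $24$-dimensional space $f^\perp/\BC f$.
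\item[(B)] \emph{The vanishing theorem} \cite{FGZ}. For $\alpha\neq0$, the relative semi-infinite cohomology of $\tV_\alpha$ is $\Fg_\alpha$, concentrated in degree $0$.
\end{itemize}
Let $O$ be an endomorphism of $\tV_\alpha$ commuting with all $L_j$. By (B) and the Hopf trace formula,
\begin{equation}\label{EP}
\tr(O\,|\,\Fg_\alpha)=\Big[\prod_{j\geq1}(1-q^j)^2\,\tr\big(Oq^{L_0-1}\,|\,\tV_\alpha\big)\Big]_{q^0}.
\end{equation}

\subsection{Removing two bosons}
\begin{lemma}\label{Phi}
There are a linear map $\Phi:\Fg\to V/TV$ and a graded subalgebra $\Fa\subset\Fg$, both compatible with isometries of $\Lambda$, such that $\Phi|_\Fa$ is a Lie homomorphism. The subalgebra contains the $e^\alpha$ with $(\alpha,\alpha)=2$, the states $\mu_{-1}e^{jf}$ with $\mu\perp f$, and all $\Fg_v$ with $(f,v)=\pm1$. The map $\Phi$ is the obvious one on states which lie in $V$, and
\[ \Phi(y_{-1}e^{jf})=e^{jf},\qquad \Phi(y'_{-1}e^{jf})=-L^V_{-2}e^{jf}, \]
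where $L^V$ are the Virasoro operators of $V$.
\end{lemma}
\begin{proof}
Let $\tV^\circ$ be the vertex algebra obtained by inverting $y_{-1}$. (Embed $y,y'$ as $\gamma,\pm\partial\beta$ in the $\beta\gamma$-system on $\BC^*$ \cite{MSV}.) It contains the subalgebra $K=V\otimes\BC[y_{-1}^{\pm1},y_{-2},\dots]$.

Filter $\tV^\circ$ by the degree in $y'$. For $j\geq2$ the leading term of $L_{-j}$ is multiplication by $y_{-1}y'_{1-j}+\dots+y_{1-j}y'_{-1}$. These elements are free polynomial generators of $\tV^\circ$ over $K$. By the Poincar\'e-Birkhoff-Witt theorem,
\[ \tV^\circ=K\oplus\sum_{j\geq2}L_{-j}\tV^\circ. \]
Both summands are stable under $T=L_{-1}$, so $\tV^\circ$ modulo spurious vectors is $K/TK$. We define $\Phi$ by composing with the homomorphism $K\to V$ which sends $y_{-1}$ to $1$ and the other $y_{-j}$ to $0$.

Let $\Fa$ be the image of those $a\in P$ which are congruent, modulo spurious vectors of $\tV^\circ$, to a primary vector $a'\in K$ of weight $1$. Zero modes of such primary vectors commute with all $L_j$. Together with skew-symmetry this gives
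\[ a_{(0)}b\equiv a_{(0)}b'\equiv-b'_{(0)}a\equiv-b'_{(0)}a'\equiv a'_{(0)}b'. \]
Hence $\Fa$ is a subalgebra on which $\Phi$ preserves brackets.

The listed states lie in $K$, except for those involving $y'_{-1}e^{jf}$. The vector $b=y_{-1}^{-1}e^{jf}$ is primary of weight $-1$. Since the central charge is $26$, the spurious vector $(L_{-2}+\frac32L_{-1}^2)b$ is primary. Subtracting it from $y'_{-1}e^{jf}$ leaves
\[ -y_{-1}^{-1}L^V_{-2}e^{jf}+y_{-3}y_{-1}^{-2}e^{jf}-\tfrac32T^2b\ \in K. \]
So this state lies in $\Fa$ and has the stated image. Finally $\Fg_v\subset\Fa$ by (A).
\end{proof}

\section{Equivariant sheaves}\label{sec:sheaves}
\subsection{Descendants}
In this section all sheaves and Ext groups on $S$ are $H$-equivariant. For families over a base $B$ we write $\chi(\CE,\CF)\in K(B)$ for the class of the relative $R\Hom$. Serre duality gives $\chi(\CE,\CF)=\chi(\CF,\CE)^\vee$. We write $\sE e^t$ for the twist of a class $\sE$ by a line bundle with first Chern class $t$, and $e(\sE e^t)=\sum_ic_i(\sE)t^{\mathrm{rk}\,\sE-i}$. The coefficient of $t^{-1}$ is denoted by $\Res_t$.

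A family $\CE$ has a Chern character $\sum_j\CE_j$ with $\CE_j\in H^{2j}(B)\otimes\Lambda$. All its descendants are recorded by
\[ \Psi(\CE)=\exp\Big(\sum_{j\geq1}(j-1)!\,(\CE_j)_{-j}\Big)e^{\CE_0}\ \in H^*(B)\otimes V. \]
The construction of \cite{Joy} takes the form
\begin{equation}\label{Joyce}
\Psi(\CE e^t)=e^{tT}\Psi(\CE),\qquad
Y(\Psi(\CE),t)\Psi(\CF)=\eps(\CE_0,\CF_0)\,e\big(\chi(\CF,\CE)e^t\big)\,\Psi(\CE e^t+\CF).
\end{equation}
To check this, write the two Chern characters formally as $\sum a_ie^{x_i}$ and $\sum b_le^{x'_l}$. Then $\Psi(\CE)$ is the normally ordered product of the fields $e^{a_i}$ at the points $x_i$. Wick's theorem produces the factor $\prod(t+x_i-x'_l)^{(a_i,b_l)}$, which is the Euler class by Riemann-Roch.

Let $\sE=[E^0\to E^1]$ be a complex of vector bundles on a smooth $B$. The scheme $\p(\sE)$ of lines in its kernel is the zero locus of a section of $E^1(1)$ on $\p(E^0)$, so it has a virtual class. With $t=c_1(\CO(1))$, the pushforward to $B$ is
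\begin{equation}\label{proj}
a(t)\cap[\p(\sE)]^{\vir}\longmapsto\Res_t\frac{a(t)}{e(\sE e^t)}.
\end{equation}
As in \cite{Ob}, we use that a virtual class on a projective scheme depends only on the $K$-class of the virtual tangent bundle \cite{Sie}.

\subsection{Root spaces}
For an algebraic class $v\in\Lambda$ of rank $1$, let $\sM(v)$ be the moduli space of equivariant torsion-free sheaves of class $v$, with universal sheaf $\CF$. Up to twisting by equivariant line bundles it is a union of components of fixed loci $(S^{[n]})^H$. It is smooth and projective of dimension $2-(v,v)$. Define
\[ \iota:H^*(\sM(v),\BC)\to V_v/TV_v,\qquad \iota(\lambda)=\int_{\sM(v)}\lambda\,\Psi(\CF). \]
By \eqref{Joyce} this does not depend on the normalization of $\CF$.

\begin{prop}\label{roots}
The maps $\iota$ and $\Phi|_{\Fg_v}$ are injective and have the same image. If $x_i\in\Fg_v$ and $x^i\in\Fg_{-v}$ are dual bases, then
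\begin{equation}\label{casimir}
\int_{\sM(v)}\Psi(\CF)\otimes\Psi(-\CF)=\eps(v,v)\sum_i\Phi(x_i)\otimes\Phi(x^i).
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: Injectivity of $\iota$.}
A non-zero map between two sheaves in $\sM(v)$ is an isomorphism. So $\sM(v)$ has at most one point if $(v,v)=2$. In positive dimension, this property and Serre duality are the inputs of Markman's argument \cite{Mar}, which identifies the diagonal with a Chern class of $-\chi(\CF,\CF)$ on $\sM(v)^2$. Hence the components of the $\CF_j$ generate the cohomology. In particular $\sM(v)$ is connected and has only even cohomology, and $\iota$ is injective as a map to $V_v$.

Normalize $\CF$ so that $(f,\CF_1)=0$. Then the image is killed by the Heisenberg mode $f_1$. This mode is locally nilpotent and $[f_1,T]=1$ on $V_v$, so $\ker f_1\cap TV_v=0$. Thus $\iota$ is injective.

We now prove the following statement.
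\begin{itemize}
\item[$(*)_v$] There is an isomorphism $\jmath:H^*(\sM(v))\to\Fg_v$ with $\Phi\jmath=\iota$, which takes the Poincar\'e pairing to $(a,\vartheta b)$ up to an overall sign.
\end{itemize}

\emph{Step 2: The analogue of $(*)$ for the Hilbert schemes of $S'$.}
Identify $\Lambda_\BC$ with $H^*(S',\BC)$ by the Mukai vector, and let $o=(1,0,0)$. Consider the fields $\sX=e^{-f}$ and $J=f_{-1}=-\partial\sX/\sX$, and the Virasoro field $\omega'$ of $H^2(S')$, which has central charge $22$. For $j\geq1$, $\alpha\in H^2(S')$ and the point class $\pt$, put
\[
b_j(\pt)=\tfrac1j\sX^j,\qquad b_j(\alpha)=-\alpha\sX^j,\qquad b_j(1)=(-j\omega'-\partial o+j^2\partial J)\sX^j,
\]
with free field normal ordering. Set $\pt^+=y$, $\alpha^+=-\alpha$ and $1^+=y'$. By Lemma~\ref{Phi}, for $\eta$ of complex degree $\deg\eta$,
\[ b_j(\eta)\equiv j^{1-\deg\eta}\,\Phi(\eta^+_{-1}e^{-jf})\mod TV. \]

Use the universal ideal sheaf $\CI$ to lift $\iota$ to $V$. We claim that $\iota$ intertwines the Nakajima operator $\Fq_j(\eta)$ with $b_j(\eta)_{(0)}$. The family $\CO_\Delta$ has Chern character $f+\sum\alpha_i\otimes\alpha^i+\pt\otimes(o-f)$, where $\alpha_i,\alpha^i$ are Poincar\'e dual bases of $H^2(S')$. Hence $b_1(\eta)=\int_{S'}\eta\,\Psi(-\CO_\Delta)$. The nested Hilbert scheme which defines $\Fq_1$ is $\p(R\Hom(\CI,\CO_\Delta))$, and it has the expected dimension. So \eqref{Joyce} and \eqref{proj} give the claim for $j=1$. They also show that Lehn's derivative $\Fq_1'(1)$, which inserts $c_1(\CO(1))$, corresponds to $b_1(1)_{(1)}$.

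By \cite{Lehn} we have $[\Fq_1'(1),\Fq_j(\eta)]=-j\Fq_{j+1}(\eta)$. Since $[a_{(1)},b_{(0)}]=-(b_{(0)}a)_{(1)}$, the claim follows by induction from
\begin{equation}\label{ope}
b_j(\eta)_{(0)}b_1(1)\equiv-j\,Tb_{j+1}(\eta)\mod T^2V.
\end{equation}
To verify \eqref{ope}, put $s=w'-w$. We have $\partial o(w')\sX^j(w)\sim j\sX^j(w)/s^2$ and $\partial o(w')\partial J(w)\sim-6/s^4$. For $\eta=\pt,\alpha,1$, the singular part of $b_j(\eta)(w')\,b_1(1)(w)$ is therefore that of $\sX^j(w')\sX(w)$ times
\[
-\frac1{s^2},\qquad \frac{j\alpha(w')+\alpha(w)}{s^2},\qquad
\frac{6(j+1)^2}{s^4}+\frac{jR(w')+R(w)+(j^2-1)\partial J(w)}{s^2}
\]
respectively, where $R=(j+1)\omega'+\partial o-j^2\partial J$. The residues are
\[ -j\,\partial b_{j+1}(\pt),\qquad -j\,\partial b_{j+1}(\alpha),\qquad -j\,\partial b_{j+1}(1)-j^3\partial^2(J\sX^{j+1}). \]
This proves \eqref{ope}.

Define $\jmath$ by sending the vacuum to $e^{[\CO_{S'}]}$ and $\Fq_j(\eta)$ to $j^{1-\deg\eta}\sD_{-j}(\eta^+)$. It is an isomorphism by (A), and $\Phi\jmath=\iota$. Contracting two operators gives $(-1)^{j-1}j\int\eta\eta'$ for the Poincar\'e pairing and $-j\int\eta\eta'$ for $(a,\vartheta b)$. So the two pairings agree up to a sign which depends only on the number of points. Twisting $\CI$ by a line bundle acts by an isometry of $\Lambda$ and preserves these conclusions.

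\emph{Step 3: Very positive classes.}
On $S'$ write $v=[L]-n'f$ for a line bundle $L$. If $n'<0$, then $\sM(v)$ is empty and $\Fg_v=0$. Otherwise choose an exceptional divisor $D'$ which is ample over $S/H$. The McKay equivalence is flat pullback to the universal cluster, which is an integral surface, followed by pushforward along its birational map to $S$. By relative Serre vanishing, for $l\gg0$ it takes $I_Z\otimes L(lD')$ to a torsion-free sheaf for every $Z\in S'^{[n']}$. This embeds $S'^{[n']}$ as an open and closed subscheme of the connected space $\sM(v\otimes\CO(lD'))$. So $(*)$ holds for the class $v\otimes\CO(lD')$.

\emph{Step 4: Reflections.}
Let $s$ be a simple equivariant sheaf supported on a non-free orbit. The classes of such sheaves are the simple roots of the affine root systems of the singularities of $S/H$. The reflections in them generate a group which contains the tensor product with $\CO(D')$. It remains to see that these reflections preserve $(*)$.

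Consider the correspondence of inclusions $I'\subset I$ with $I/I'\cong s$. Since $s$ is simple, it equals $\p(R\Hom(\CF,s))$ over $\sM(v)$ and $\p(R\Hom(s,\CF')[1])$ over $\sM(v-s)$. The two virtual tangent bundles agree in $K$-theory, because
\[ \chi(I,I)=\chi(I',I')+\chi(I,I/I')+\chi(I/I',I'). \]
By \eqref{Joyce} and \eqref{proj}, $\iota$ takes this correspondence and its transpose to $\pm e^{-s}_{(0)}$ and $\pm e^s_{(0)}$, with signs depending only on $v$ and $s$.

So $e^s_{(0)}$ and $-e^{-s}_{(0)}$ generate an action of $\mathfrak{sl}_2$ on each of the finite-dimensional spaces $\bigoplus_jH^*(\sM(v+js))$ and $\bigoplus_j\Fg_{v+js}$, and $\iota$ and $\Phi$ are equivariant. On the second space the two operators are adjoint for $(a,\vartheta b)$. On the first they are adjoint once the Poincar\'e pairings are multiplied by suitable signs. The Weyl element of $\mathrm{SL}_2$ is then an isometry of both spaces, and it carries $(*)_v$ to the reflected class. This proves $(*)_v$ for all $v$.

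\emph{Step 5: The sign.}
Since $\vartheta\Psi(\CF)=\Psi(-\CF)$, statement $(*)_v$ gives \eqref{casimir} up to sign. Apply the Lie bracket to both sides. By \eqref{Joyce} the left side becomes
\[ \eps(v,v)\Res_t\int t^{-2}e(T_{\sM(v)}e^t)\,\Psi(\CF e^t-\CF)=\eps(v,v)\,e(\sM(v))\,v_{-1}. \]
By invariance of the pairing the right side becomes $\eps(v,v)\dim(\Fg_v)\,v_{-1}$. As $e(\sM(v))=\dim\Fg_v$, the sign in \eqref{casimir} is correct.
\end{proof}

From now on we identify $H^*(\sM(v))$ with $\Fg_v$. This is compatible with the action of $g$.

\section{Analysis of the orbifold cap}\label{sec:cap}
\subsection{Degeneration}
Let $\mathcal Y=[(S\times\p^1)/H]$, where $H$ acts on the coordinate $x$ of $\p^1$. We use the relative and rubber Hilbert schemes of $\mathcal Y$ \cite{LW,Zhou}. They parametrize $H$-invariant subschemes of expansions of $S\times\p^1$, with the rubber torus acting on $x$ with weight one. Their obstruction theories are the invariant parts of those for $S\times\p^1$.

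All cosections used in \cite[Sec.~4]{Ob} in rank $1$ are $H$-equivariant and take values in $H^2(S,\CO_S)$, on which $H$ acts trivially. They therefore stay surjective on the invariant parts. So reduced classes are defined, and they vanish wherever \cite{Ob} provides a second cosection.

Let $v,v_0$ be classes of invariant ideal sheaves of colength $n$. Consider the rubber Hilbert scheme of invariant curves with fibers in $\sM(v)$ over $\infty$ and in $\sM(v_0)$ over $0$. We require the curve in $S\times\p^1$ to have $\ch_3=Mm$ and class $\beta+n[\p^1]$, for any $\beta$ with $G$-average $M\gamma$. Only finitely many $\beta$ occur. The reduced class defines an operator
\[ \sR_{v,v_0}:H^*(\sM(v))\to H^*(\sM(v_0)). \]

Let $\varrho\to0$ in the Tate curve. Then $X$ degenerates to $\mathcal Y$ with the fiber over $\infty$ glued to the fiber over $0$ by $g$. The total space is a smooth Deligne-Mumford stack, and the symplectic form of $S$ is defined on the whole family. We apply the degeneration formula \cite{LW,Zhou} to reduced classes, as in \cite{MPT} and \cite[Sec.~5.1]{Ob}. It expresses $(D\cdot\gamma)\DT^X$ as the invariant of $\mathcal Y$ relative to both fibers, with insertion $\tau_0(\omega D)$ and with the graph of $g$ on $(S^{[n]})^H$ as relative condition.

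The class $\omega$ pulls back to $M$ points of $\p^1$, while integration over $\mathcal Y$ divides by $M$. So the insertion is that of one point of $\p^1$ times $D$, evaluated on the curve in $S\times\p^1$. Rigidification \cite[Sec.~3]{MO} replaces it by the factor $D\cdot\beta=M\,D\cdot\gamma$ in front of the rubber invariant. Hence
\begin{equation}\label{degen}
\DT^X_{m,(\gamma,n)}=M\sum_v\tr\big(g^{-1}\sR_{v,gv}\big).
\end{equation}

\subsection{Localization}
Let $r\geq1$ and $k=\varphi^r$. Let $v,u$ be algebraic classes of ranks $1$ and $0$ which satisfy \eqref{closed}. Put $v'=v-u$, and choose dual bases $x_i\in\Fg_{v'}$ and $x^i\in\Fg_{-v'}$. Define
\[
\sT_r(v,u)=\eps(u+ku,v')\,\tr\Big(a\mapsto g^{-1}\sum_i\big[x_i,k[x^i,a]\big]\ \Big|\ \Fg_v\Big).
\]

\begin{prop}\label{DTtrace}
With $\bar v,\bar w$ as in Theorem~\ref{thm:main},
\[ \DT^X_{m,(\gamma,n)}=-\sum_{r\geq1}\frac1r\sum_{(v,u)}(-1)^{s_r(v,u)}\,\sT_r(v,u), \]
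where $(v,u)$ runs over the solutions of \eqref{closed} in $\Lambda$ with averages $\bar v$ and $\bar w/r$.
\end{prop}
\begin{proof}
Consider the Hilbert scheme of $\mathcal Y$ relative to the fiber over $\infty$, with the numerical data above. Let $\CE$ be the derived restriction of the universal ideal to the fiber over $0$, and require it to have class $v_0=gv$. Let $\BC^*$ scale $x$ with weight $t$. For $\lambda\in H^*(\sM(v))$, the equivariant reduced integral of $\mathrm{ev}_\infty^*(\lambda)\Psi(\CE)$ has no negative powers of $t$. We compute its $t^{-1}$-coefficient by localization \cite{CKL}, following \cite[Sec.~4]{Ob}.

The pure rubber component has a normal line bundle of weight $t$ and contributes $\iota(\sR_{v,gv}\lambda)$. The mixed components have two cosections and contribute zero \cite[Sec.~4.5]{Ob}. The remaining components parametrize graded ideals $\bigoplus I_jx^j$, where $I_0\subset I_1\subset\cdots$ are invariant ideals on $S$. Every strict inclusion yields a cosection, so only flags with one step contribute \cite[Sec.~4.3]{Ob}. These have the form
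\[ I_0=\dots=I_{r-1}=\CK\ \subset\ \CF=I_r=I_{r+1}=\cdots. \]
Let $\CQ=\CF/\CK$ have class $u$. Then $\CE=\CK+k\CQ e^{rt}$ in $K$-theory. The numerical conditions say that $\bar u=\bar w/r$ and that \eqref{closed} holds.

Let $\CF'$ be the universal sheaf on $\sM(v')$. Since $D\cdot\gamma>0$, there are no non-zero maps from a sheaf in $\sM(v)$ to one in $\sM(v')$. Hence $R\Hom(\CF',\CF)$ has two terms, and the fixed locus is its projectivization over $\sM(v')\times\sM(v)$, with $\CK=\CF'\otimes\CO(-1)$. Taking invariants in \cite[Secs.~4.2, 4.4]{Ob}, the reduced virtual tangent bundle and the virtual normal bundle are
\[
T_{\sM(v')}+T_{\sM(v)}+\chi(\CK,\CF)-\CO,\qquad
\sum_{j=1}^{r-1}\chi(\CK,\varphi^j\CQ)e^{jt}-\sum_{j=1}^{r}\big(\chi(\CK,\varphi^j\CQ)e^{jt}\big)^\vee.
\]
The first is that of the virtual projective bundle. In the Euler class of the second, the terms with $j<r$ cancel up to sign. After rescaling $t$ by $r$ we obtain
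\begin{equation}\label{loc}
\iota(\sR_{v,gv}\lambda)=-\sum_{r,u}\frac{(-1)^{s_r(v,u)}}r\Res_t\int_{[\p]^{\vir}}\lambda\;e\big(\chi(\CK,k\CQ)e^t\big)\,\Psi(\CK+k\CQ e^t).
\end{equation}

By \eqref{Joyce}, the residue of the last two factors equals $-\eps(ku,v')\,[\Psi(\CF'),k\Psi(\CQ)]$ in $V/TV$. By \eqref{proj}, and by \eqref{Joyce} with $t$ replaced by $-t$, the pushforward of $\Psi(\CQ)$ to $\sM(v')\times\sM(v)$ is
\[
\Res_t\frac{\Psi(\CF-\CF'e^{-t})}{e(\chi(\CF',\CF)e^t)}=-\eps(v,v')\,[\Psi(-\CF'),\Psi(\CF)].
\]
Now integrate over $\sM(v')$ using \eqref{casimir}. By Lemma~\ref{Phi}, the residue of the integral in \eqref{loc} is
\[ \eps(u+ku,v')\,\Phi\Big(\sum_i\big[x_i,k[x^i,\lambda]\big]\Big). \]
Inserting this into \eqref{degen} gives $M$ times the asserted sum, restricted to the classes $v$ of ideal sheaves.

For a general solution of \eqref{closed}, the non-equivariant class underlying $v$ is $G$-invariant, hence equal to $(1,0,1-n)$. So the sheaves in $\sM(v)$ are invariant ideal sheaves twisted by a unique character of $H$. Twisting $v$ and $u$ by the same character changes neither $s_r$ nor the trace defined by the integral in \eqref{loc}. Summing over the $M$ characters absorbs the factor $M$.
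\end{proof}

\section{Evaluation of the trace}\label{sec:trace}
\subsection{Sewing a handle}
Let $0<q_0<p<1$. We continue analytically from real parameters, and take fractional powers to be positive there. Put
\[
\Theta(w)=(w^{1/2}-w^{-1/2})\prod_{j\geq1}\frac{(1-wq_0^j)(1-w^{-1}q_0^j)}{(1-q_0^j)^2},\qquad
\zeta(w)=\frac{\Theta(w)}{\Theta(w/p)}.
\]
On the torus $\BC^*/q_0^\BZ$, the function $\zeta$ is a local coordinate at $1$ and $1/\zeta$ is one at $p$. For small $\tq>0$, remove discs at these two points and identify $w$ near $1$ with $w'$ near $p$ when $\zeta(w)=\tq\,\zeta(w')$.

The result is a real curve of genus two, and the image of the upper half plane is a pair of pants. We identify the curve with $C$ and the pair of pants with $\Sigma$. The first vertex lies near $1$, the edge $\ell_0$ crosses the cylinder $p<|w|<1$, the edge $\ell_1$ crosses the complementary cylinder, and $\ell_2$ crosses the new neck. The form $d\log\zeta$ descends to $C$ and has no $A_1$-period. Since $\zeta(q_0w)=p^{-1}\zeta(w)$, its periods give
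\begin{equation}\label{periods}
e^{2\pi i\Omega_{12}}=p,\qquad e^{2\pi i\Omega_{22}}=\tq,\qquad\text{while}\qquad q=e^{2\pi i\Omega_{11}}=q_0\,(1+O(\tq)).
\end{equation}

Let $U$ and $c=c(v,u)$ be as in \eqref{closed}. Let $\Fock(a)$ be the Heisenberg module of $U_\BC$ with momentum $a$, with vertex operators taken without cocycle. For $a=\prod(\mu_i)_{-j_i}e^v$ and $b=\prod(\nu_i)_{-l_i}e^{-gv}$, form the torus correlation function
\[
\big(p\,\Theta(p)^2\big)^{(v,v)/2}\,\tr\Big(\prod\mu_i(w_i)dw_i\prod\nu_i(w_i')dw_i'\;Y(e^v,1)\,Y(e^{-gv},p)\,k\,q_0^{L_0}\ \Big|\ \Fock(u)\Big).
\]
Multiply by $\prod\zeta(w_i)^{-j_i}\prod\zeta(w_i')^{l_i}$ and take the residues at $w_i=1$ and $w_i'=p$. Call the result $\langle a,b\rangle$. Pair $\Fock(gv)$ with $\Fock(-gv)$ so that the ground states pair to $1$ and $\mu_j$ is adjoint to $-\mu_{-j}$. Define
\[ Z_U(c)=\sum_a\tq^{\,L_0(a)}\langle a,b_a\rangle, \]
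where $a$ runs over a homogeneous basis of $\Fock(v)$ and the $b_a$ are dual to the $ga$. Let $Z_0=Z_\BQ(0)$ for the trivial representation.

The next lemma is a twisted form of the familiar bosonization formulas.

\begin{lemma}\label{sewing}
We have $Z_U(c)=e^{\pi i\Pi(c)}\,\kappa(U)\,Z_0^{\dim U}$.
\end{lemma}
\begin{proof}
Insert one more current in $Z_U(c)$ and divide by $Z_U(c)$. This gives a power series in $\tq$ whose coefficients are $U_\BC$-valued $1$-forms on the torus, with monodromy $k$ and with poles only at $1$ and $p$. Since we sum over dual bases, its Laurent expansions at these points match across the neck by $g$. Its $A$-periods are given by the momenta. These conditions determine the series order by order, so it is the expansion of $\pm2\pi i\,\omega_c$. In the same way the connected two-point function is the Bergman kernel of the local system, normalized by vanishing $A$-periods.

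Let $\mathsf b_U$ be half the trace of the regular part of this kernel on the diagonal, in the coordinate $\zeta$. The operator $\tq\,\partial_{\tq}$ inserts $L_0$ on the neck, so
\begin{equation}\label{ode}
\tq\,\partial_{\tq}\log Z_U(c)=\frac1{2\pi i}\oint\Big(\frac{(2\pi i)^2}2\frac{(\omega_c,\omega_c)}{d\zeta^2}+\mathsf b_U\Big)\zeta\,d\zeta.
\end{equation}
By Rauch's variational formula the first term is $\pi i\,\tq\,\partial_{\tq}\Pi(c)$. So the quotient of $Z_U(c)/Z_U(0)$ by $e^{\pi i\Pi(c)}$ does not depend on $\tq$. At leading order in $\tq$, the same argument on the two cylinders of the torus shows that it does not depend on $p$ or $q_0/p$ either.

Let all three necks degenerate through real parameters. Then $Z_U(c)/Z_U(0)$ is asymptotic to
\[ p^{(v-u,v-u)/2}\,(q_0/p)^{(u,u)/2}\,(\tq\,\Theta(p)^2)^{(v,v)/2}. \]
The limit curve consists of two spheres with nodes at $0,1,\infty$. The regularized integrals of $dw/w$ and $dw/(w-1)$ between the nodes have real part zero, so $|e^{\pi i\Pi(c)}|$ has the same asymptotics. For the phase, let $c^*$ be the mirror image of $c$. Then $c-c^*\in\sA(U)$ and $(c-c^*)\cdot c=0$, so $\int_{c^*}\omega_c=\Pi(c)$. Complex conjugation now shows that $\Pi(c)$ is purely imaginary. Hence the quotient is $1$.

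It remains to treat $c=0$. By \eqref{ode} and the initial value $\prod_j\det(1-kq_0^j)^{-1}$, the function $Z_U(0)$ is multiplicative in $U$ and independent of the bilinear form. So let $U=\BQ[\BZ/j]$. Then $\mathsf b_U$ is the sum over the sheets of the corresponding function $\mathsf b$ on $\widehat C$.

On any curve, expand the Szeg\H{o} kernel $\theta(\int_{\zeta'}^\zeta)/(\theta(0)E(\zeta,\zeta'))$ about the midpoint, where $E$ is the prime form \cite[Ch.~II]{Fay}. The coefficient of $\zeta-\zeta'$ is
\[ \mathsf b+\frac12\sum_{a,b}\frac{\partial_a\partial_b\theta(0)}{\theta(0)}\,\frac{\omega_a\omega_b}{d\zeta^2}. \]
By \eqref{ode}, Rauch's formula and the heat equation, integrating this against $\zeta\,d\zeta/2\pi i$ over the necks of $\widehat C$ gives $\tq\,\partial_{\tq}\log(Z_U(0)\widehat\theta[\xi])$. On $C$ it gives $\tq\,\partial_{\tq}\log(Z_0\theta[\xi\lambda])$. The Szeg\H{o} kernel is characterized by its pole, so it is compatible with $\pi_*\pi^*\xi=\bigoplus\xi\lambda$. Therefore the ratio of
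\[ Z_U(0)\,\widehat\theta[\xi]\qquad\text{and}\qquad\prod_\lambda Z_0\,\theta[\xi\lambda] \]
does not depend on $\tq$. At $\tq=0$ both equal $\prod_{l\geq1}\prod_\pm\det\big(1+(\xi(B_1)k)^{\pm1}q_0^{l-1/2}\big)$, by the Jacobi triple product. So $Z_U(0)=\kappa(U)Z_0^j$.
\end{proof}

\subsection{Reduction to the transverse bosons}
Let $v,u$ be as in Proposition~\ref{DTtrace}. Split $\Lambda_\BQ\oplus\langle y,y'\rangle=\Fp\oplus\Fh$ orthogonally, where
\[ \Fp=H^0(S,\BQ)\oplus H^4(S,\BQ),\qquad \Fh=W\oplus H^2(S,\BQ)^G\oplus\langle y,y'\rangle. \]
Then $f,\bar v\in\Fp$, and the $\Fp$-component of $u$ is $(\bar v,\bar u)f$. Let $c_\Fh$ and $c_W$ be the components of $c(v,u)$.

\begin{lemma}\label{lightcone}
The trace $\sT_r(v,u)$ is the constant term in $q_0,p,\tq$ of
\[ \tq^{\,(\bar v,\bar v)/2}\,p^{-(\bar v,\bar u)}\,\frac{Z_\Fh(c_\Fh)}{q_0\,\tq\,\Theta(p)^2}. \]
\end{lemma}
\begin{proof}
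Let $a\in\Fg_v$ and $b\in\Fg_{-gv}$. Invariance of the pairing gives
\[ \sum_i\big([x_i,k[x^i,a]],b\big)=\tr\big(b_{(0)}\,k\,a_{(0)}\,|\,\Fg_{-v'}\big). \]
By \eqref{EP} and cyclicity of the trace, this is the constant term in $q_0$ and $p$ of
\begin{equation}\label{torus}
\prod_{j\geq1}(1-q_0^j)^2\,\tr\big(Y(a,1)\,pY(b,p)\,k\,q_0^{L_0-1}\,|\,\tV_u\big).
\end{equation}
By (A) we may take $a=\prod\sD_{-j_i}(\mu_i)e^\alpha$ and $b=\prod\sD_{l_i}(\nu_i)e^{-g\alpha}$ with $\mu_i,\nu_i\in\Fh$. Each $\sD_j(\mu)$ is the residue of the field $\mu(w)Y(e^{jf},w)$ at $1$ or $p$. By locality we move these fields to the left. The trace then factors into a cocycle sign, a trace for $\Fp$ and a trace for $\Fh$.

The group $G'$ acts trivially on $\Fp$. For $a_i,a_0\in\Fp$ with $\sum_{i\geq1}a_i=0$ we have the standard formula
\[
\tr\Big(\prod_{i\geq1}w_i^{(a_i,a_i)/2}Y(e^{a_i},w_i)\,q_0^{L_0}\,\Big|\,\Fock(a_0)\Big)
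=\frac{q_0^{(a_0,a_0)/2}\prod_{i\geq1}w_i^{(a_i,a_0)}\prod_{1\leq i<l}\Theta(w_i/w_l)^{(a_i,a_l)}}{\prod_j(1-q_0^j)^2}.
\]
The $\Fp$-component of $\alpha$ has square $2-(v_W,v_W)$, where $v_W=v-\bar v$, and it pairs to $1$ with $f$. So each $Y(e^{jf},w)$ contributes $\zeta(w)^j$, and the two remaining exponentials contribute $p^{-(\bar v,\bar u)}\Theta(1/p)^{(v_W,v_W)-2}$. With $\alpha'=\alpha-u=g\alpha-ku$, expression \eqref{torus} becomes
\[ \eps(\alpha,\alpha')\,\eps(g\alpha,ku)\,\frac{p^{-(\bar v,\bar u)}}{q_0\,\Theta(p)^2}\,\langle a,b\rangle, \]
where $a,b$ are now read as monomials in the Fock modules of $\Fh$.

By the commutation relations of the $\sD_j$, the pairing between $\Fg_{gv}$ and $\Fg_{-gv}$ is $\eps(g\alpha,g\alpha)$ times the Fock pairing. The total sign in $\sT_r(v,u)$ is therefore
\[ \eps(u+ku,v')\,\eps(\alpha,\alpha')\,\eps(g\alpha,ku)\,\eps(g\alpha,g\alpha)=\eps(u+ku,v'-\alpha')=1, \]
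because $v'-\alpha'\in\BZ f$ and $u$ has rank $0$. Finally, $\Fg_v$ corresponds to the part of $\Fock(v_W)$ on which $L_0=1-(\bar v,\bar v)/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By Lemma~\ref{sewing},
\[ Z_\Fh(c_\Fh)=q^{(\bar u,\bar u)/2}\,e^{\pi i\Pi(c_W)}\,\kappa(W)\,Z_0^{24}. \]
Write the constant term in Lemma~\ref{lightcone} as a contour integral. For small $\tq$ we may change the variable from $q_0$ to $q$, by \eqref{periods}. This gives
\begin{equation}\label{Xi}
\sT_r(v,u)=\Big[\kappa(W)\,e^{\pi i\Pi(c_W)}\,\Xi\Big]_{q^{-(\bar u,\bar u)/2}\,p^{(\bar v,\bar u)}\,\tq^{-(\bar v,\bar v)/2}},
\qquad
\Xi=\frac{\partial\log q_0}{\partial\log q}\,\frac{Z_0^{24}}{q_0\,\tq\,\Theta(p)^2}.
\end{equation}
The function $\Xi$ does not depend on $G$, $r$, $v$ or $u$.

To identify it, take $G$ trivial and $\gamma$ primitive. Proposition~\ref{DTtrace} and the primitive case of \eqref{Ob} show that $\Xi$ and $1/\chi_{10}$ have the same coefficient of $q^j$ for $j\geq-1$. For $j<-1$ the coefficient of $1/\chi_{10}$ is zero. So is that of $\Xi$, since \eqref{torus} has no constant term when $(u,u)>2$. Hence $\Xi=1/\chi_{10}$.

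For $\bar u=\bar w/r$ we have
\[ -\tfrac12(\bar u,\bar u)=\frac{M\gamma^2}{2r^2},\qquad (\bar v,\bar u)=\frac mr,\qquad -\tfrac12(\bar v,\bar v)=\frac{n-1}M. \]
Insert \eqref{Xi} into Proposition~\ref{DTtrace}. The series \eqref{F} converges locally uniformly because $W$ is positive definite, so we may sum under the integral. This proves the theorem. \qed

\section{Proofs of the remaining results}\label{sec:rest}
\subsection{A quadratic refinement}
For modularity we must show that $\sF_r$ has no monodromy around the locus of products of elliptic curves. This depends on the precise sign which came out of the localization. We fix $r$ and write $s(c)=s_r(v,u)$ and $v'=v-u$ for $c=c(v,u)$.

\begin{lemma}\label{quad}
Let $c=c(v,u)$ and $c_1=c(v_1,u_1)$ lie in $H_1(\Sigma,\Lambda)$, with $\bar v_1=\bar u_1=0$. Then
\[ s(c+c_1)\equiv s(c)+s(c_1)+c\cdot c_1\pmod2. \]
\end{lemma}
\begin{proof}
Push the graph off itself. The two copies meet only near the vertices, and adding the local contributions gives
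\begin{equation}\label{int}
c\cdot c_1=\pm(v',(1-k)u_1).
\end{equation}
Let $\nu=1+\varphi+\dots+\varphi^{r-1}$, so that $s(c)=(v',\varphi\nu u)$. We claim that $(v_1',\varphi\nu u)=(v',\nu u_1)$. This can be checked on each pair of conjugate eigenspaces of $G'$.

If $g\neq1$, then $v'=\eta u$ and $v_1'=\eta u_1$ with $\eta=(g-k)/(1-g)$. The adjoints of $\eta$ and $\varphi\nu$ are $k^{-1}\eta$ and $k^{-1}\nu$, which gives the claim. If $g=1$ and $k\neq1$, then $u=u_1=0$. If $g=k=1$ and $\varphi\neq1$, then $\nu=0$. On the invariants $v_1'=u_1=0$.

Hence $s(c+c_1)-s(c)-s(c_1)=(v',(1+\varphi)\nu u_1)\equiv(v',(1-k)u_1)$.
\end{proof}

On $H_1(C,\Lambda)=\sA(\Lambda)\oplus H_1(\Sigma,\Lambda)$ define $Q(\alpha+c)=\alpha\cdot c+s(c)\in\BZ/2$. A separating simple closed curve $\delta$ has trivial monodromy, so it defines a cycle $\delta\otimes w$ for each $w\in\Lambda$.

\begin{lemma}\label{sep}
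We have $Q(\delta\otimes w)=0$.
\end{lemma}
\begin{proof}
Let $\widetilde C\to C$ be the cover with group $H_1(\Sigma,\BZ)=\BZ^2$, whose generators we denote by $k$ and $g$. For $b\in H_1(\widetilde C,\BZ)$ compare $Q(b\otimes w)$ with
\[ Q'(b)=\sum_{t\in(\BZ^2\setminus0)/\pm}(b\cdot tb)\,(w,tw)\ \in\BZ/2. \]
The $\Sigma$-component of $b\otimes w$ has average zero. By Lemma~\ref{quad}, and since $(w,w)$ is even, both functions are quadratic with polarization $\sum_t(b\cdot tb')(w,tw)$. So it suffices to compare them on generators.

The group $H_1(\widetilde C,\BZ)$ is generated by the lifts of the meridians and the translates of the hexagon $b_0=c(1-k,1-g)$. Both functions vanish on the meridians. By \eqref{int}, the numbers $b_0\cdot tb_0$ are up to sign the coefficients of
\[ (g^{-1}-k^{-1})(1-k)(1-g)=(k-k^{-1})-(g-g^{-1})+(gk^{-1}-kg^{-1}). \]
Thus $Q'(b_0)=(w,kw)+(w,gw)+(gw,kw)$. On the other hand, with $a_j=(w,\varphi^jw)$ and $a_j'=(gw,\varphi^jw)$,
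\[
Q(b_0\otimes w)=\sum_{j=1}^r\big((g-k)w,\varphi^j(1-g)w\big)=\sum_{j=1}^r(a_j'+a'_{r-j}-a_j-a_{r-j})\equiv a_r+a_0'+a_r'.
\]
The two values agree, and likewise for the translates. Hence $Q(b\otimes w)=Q'(b)$ for all $b$. A lift of $\delta$ is disjoint from its other translates, so $Q'$ vanishes on it.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:modular}}
We recall the theta transformation formula in invariant form \cite{LV}. A rational Lagrangian $\sA'\subset H_1(C,W)$ defines a period $\Pi'$ as in Section~\ref{sec:forms}. A theta series for $\sA'$ is a sum
\[
\theta_\phi=\sum_{c\bmod\sA'}\phi(c)\,e^{\pi i\Pi'(c)},\qquad \phi(c+\alpha)=e^{-\pi i\,\alpha\cdot c}\phi(c)\quad(\alpha\in\sA'),
\]
where on a complement of $\sA'$ the function $\phi$ is periodic and supported on a lattice. A cycle $b$ acts on these functions by $(\rho_b\phi)(c)=e^{-\pi i\,b\cdot c}\phi(c+b)$. For $b\in\sA'$ this is multiplication by $e^{-2\pi i\,b\cdot c}$.

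Passing from $\sA$ to $\sA'$ gives $\theta_\phi=j(W)^{1/2}\theta_{\phi'}$. Here $\phi\mapsto\phi'$ is a Fourier transform which commutes with all $\rho_b$. The factor $j(W)$ compares the trivializations of $\det H^{1,0}(C,W)$ by $\sA$-periods and by $\sA'$-periods.

By definition $\sF_r(\bar v,\bar u)=\kappa(W)\theta_\phi$ for the Lagrangian $\sA(W)$, where $\phi(c_W)=(-1)^{s(c)}$ on the cycles occurring in \eqref{F}. Let $b\in H_1(C,\Lambda)$ have average zero. Lemma~\ref{quad} gives $\rho_b\phi=(-1)^{Q(b)}\phi$. For a separating curve $\delta$, Lemma~\ref{sep} therefore shows
\begin{equation}\label{inv}
\rho_{\delta\otimes w}\,\phi=\phi\qquad\text{for all }w\in\Lambda.
\end{equation}

\emph{Descent to $\BH_2$.}
The period map makes $\CT$ the universal cover of the complement of the product locus in $\BH_2$. Take any branch of $\sF_r$ near a point of this locus. It corresponds to pinching a separating curve $\delta$, and the plumbing parameter $\eta$ is a local equation of the locus \cite[Ch.~III]{Fay}.

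Let $U$ be an irreducible rational representation of $G'$. If its local system is trivial, then $\delta\otimes U=0$. Otherwise $H_1(C,U)$ has dimension two over the field $\mathrm{End}(U)$, so the isotropic subspace $\delta\otimes U$ is zero or Lagrangian. Put $\sA'(U)=\delta\otimes U$ if this is non-zero, and $\sA'(U)=\sA(U)$ otherwise. Extend the definition to all $U$ by direct sums. Then $j(U)$ is multiplicative in $U$ up to constants, and $j(\BQ)=1$.

Rewrite $\theta_\phi$ and all the $\widehat\theta[\xi]$ in $\kappa(W)$ in terms of $\sA'$. The factors $j^{1/2}$ cancel. Near $\eta=0$ we use the Picard-Lefschetz formula
\[ e^{\pi i\Pi'(c)}=\eta^{(\mu(c),\mu(c))/2}\cdot(\text{holomorphic unit}),\qquad (\mu(c),w)=(\delta\otimes w)\cdot c. \]

First consider $\widehat\theta[\xi]$. Its characteristic vanishes on the lifts of $\delta$. So the vectors $\mu(c)$ which occur lie in $\BZ^j$ and have coordinate sum zero, and their squares are even. The rewritten series is thus holomorphic in $\eta$. At $\eta=0$ it is, up to a unit, a product of theta functions on the elliptic components of the cover. This is non-zero for general $\xi$, as are the numerators in \eqref{kappa}. Hence the rewritten $\kappa(W)$ is a holomorphic unit.

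Now consider $\theta_{\phi'}$. By \eqref{inv}, on the support of $\phi'$ the vector $\mu(c)\in W$ pairs integrally with $\Lambda$. As $\Lambda$ is even and unimodular and $W$ is positive definite, $(\mu(c),\mu(c))/2$ is a non-negative integer. So $\theta_{\phi'}$ is holomorphic in $\eta$ as well.

Every branch of $\sF_r$ therefore extends holomorphically across the product locus. Since $\BH_2$ is simply connected, $\sF_r$ is a holomorphic function on $\BH_2$.

\emph{Transformation law.}
Choose $\xi$ general of finite order. A subgroup of finite index in the pointed mapping class group preserves the local systems and acts on their integral homology through arbitrarily deep congruence subgroups. On such a subgroup, $\theta_\phi$ and the series in \eqref{kappa} are multiplied by the square roots of their automorphy factors, up to eighth roots of unity.

As before, the factors from $\theta_\phi$ and from the denominators of $\kappa(W)$ cancel. The numerators contain $d$ theta constants of $C$, counted with sign. So $\sF_r$ has weight $d/2$, with a character of finite order, for a subgroup of finite index in $\mathrm{Sp}_4(\BZ)$. The kernel of the character is a congruence subgroup by \cite{BMS}. Holomorphy at the cusps follows from Koecher's principle. \qed

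\subsection{Proof of Theorem~\ref{thm:example}}
Here $M=N=2$ and $\gamma_h^2=(h-1)/2$. The involution generating $H$ fixes the nodes of four singular fibers and exchanges the components of the other eight. In particular an $H$-invariant divisor class has even degree on $F$. The class $u$ has degree $2/r$ on $F$, so only $r=1$ contributes.

\emph{The lattice.}
The elliptic surface $S'$ has four fibers $I_4$, eight fibers $I_1$, and Picard rank $14$. So all its sections are torsion. By the height formula a non-zero section meets the far component of every $I_4$, and there is exactly one such section, the image of $g$.

Let $F'\in\Lambda$ be the class of the structure sheaf of a smooth fiber. Project the algebraic classes in $\langle f,F'\rangle^\perp$ to $W$. The kernel is $\langle f,F'\rangle$, and the image is the frame lattice of $S'$,
\[ W'=\{(x^{(1)},\dots,x^{(4)})\in(\BZ^3)^4:\text{the four coordinate sums have the same parity}\}. \]
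In each factor the two exceptional curves of the $I_4$ are $(1,\pm1,0)$, and the other two components are $(-1,0,\pm1)$. The isometry $g$ rotates the fiber by two steps, and $\varphi$ reflects in the exceptional curves. Thus
\[ g=\mathrm{diag}(1,-1,-1),\qquad \varphi=\mathrm{diag}(-1,-1,1). \]

The class of $\CO_S$ is $g$-invariant and pairs to $\pm1$ with the difference of the two simple sheaves at a fixed point. So it projects to $(\pm\frac12,0,0)$ in each factor. The class of $\CO_{H\sigma_0}$ is $\varphi$-invariant and is a section of $S'$. So it projects to $(0,0,\pm\frac12)$. By \eqref{closed}, the $W$-components of the pairs $(v,u)$ in each factor have the form
\[ v_W=(\tfrac12+a,\,b,\,0),\qquad u_W=(0,\,b,\,\tfrac12+c),\qquad a,b,c\in\BZ, \]
where the parities of $a+b$ and of $b+c$ are the same in all four factors.

Conversely, every such pair occurs. The first Chern class underlying a lift of $v_W$ is an integral multiple of $F$, and it is made zero by a unique shift by $F'$. It remains to shift $v$ by $\BZ f$ and $u$ by $\langle f,F'\rangle$. These shifts move the exponents of $\tq,p,q$ in \eqref{Xi} through all their integer translates. Since $(u,u)$ is even, the sign is
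\[ s_1(v,u)=m-(\bar u,\bar u)-\sum(\tfrac12+c)^2\equiv m+\sum b\pmod2, \]
with sums over the four factors.

\emph{The sum.}
Let $\tau_i$ and $\kappa_i$, for $i=1,2,3$, be the Prym period and the value of $\kappa$ for the three coordinate characters. The sum of $e^{\pi i\tau_1(1/2+a)^2}$ over either parity of $a$ is $\frac12\theta_{10}(\tau_1)$, and similarly for $c$. By Theorem~\ref{thm:main} the generating series is
\[ -\frac4{\chi_{10}}\Big(\tfrac14\,\kappa_1\theta_{10}(\tau_1)\cdot\kappa_2\theta_{01}(\tau_2)\cdot\kappa_3\theta_{10}(\tau_3)\Big)^4. \]

The third character has monodromy only along $B_2$. Taking Fourier coefficients in $\xi$ in \eqref{kappa} gives $\kappa_3\theta_{a0}(2\tau_3)=\theta_{a001}(2\Omega)$ for $a=0,1$. The duplication formulas turn this into the Schottky-Jung relations $\kappa_3^2\theta_{ab}(\tau_3)^2=\theta_{a0b0}\theta_{a0b1}$. The other two characters are obtained by permuting the edges of the graph. We find
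\[
\kappa_1^2\theta_{10}(\tau_1)^2=\theta_{0100}\theta_{0110},\qquad
\kappa_2^2\theta_{01}(\tau_2)^2=\theta_{0001}\theta_{0010},\qquad
\kappa_3^2\theta_{10}(\tau_3)^2=\theta_{1000}\theta_{1001}.
\]
Since $2^{12}\chi_{10}$ is the product of the squares of the ten even theta constants, the theorem follows. \qed

\begin{thebibliography}{99}\small
\bibitem{BMS} H.~Bass, J.~Milnor, J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ and $Sp_{2n}$}, Publ. Math. IH\'ES 33 (1967).
\bibitem{BLM} A.~Bojko, W.~Lim, M.~Moreira, \emph{Virasoro constraints on moduli of sheaves and vertex algebras}, arXiv:2210.05266.
\bibitem{Bor} R.~Borcherds, \emph{The monster Lie algebra}, Adv. Math. 83 (1990).
\bibitem{BKR} T.~Bridgeland, A.~King, M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001).
\bibitem{BO} J.~Bryan, G.~Oberdieck, \emph{CHL Calabi-Yau threefolds: curve counting, Mathieu moonshine and Siegel modular forms}, arXiv:1811.06102.
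\bibitem{CKL} H.-L.~Chang, Y.-H.~Kiem, J.~Li, \emph{Torus localization and wall crossing for cosection localized virtual cycles}, Adv. Math. 308 (2017).
\bibitem{DG} A.~Dabholkar, D.~Gaiotto, \emph{Spectrum of CHL dyons from genus-two partition function}, JHEP 12 (2007), 087.
\bibitem{DeH} S.~DeHority, \emph{Affinizations of Lorentzian Kac-Moody algebras and Hilbert schemes of points on K3 surfaces}, arXiv:2007.04953.
\bibitem{Fay} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.
\bibitem{FKN} F.~Fischbach, A.~Klemm, C.~Nega, \emph{Lost chapters in CHL black holes: untwisted quarter-BPS dyons in the $\BZ_2$ model}, arXiv:2005.07712.
\bibitem{FGZ} I.~Frenkel, H.~Garland, G.~Zuckerman, \emph{Semi-infinite cohomology and string theory}, Proc. Natl. Acad. Sci. USA 83 (1986).
\bibitem{GT} P.~Goddard, C.~Thorn, \emph{Compatibility of the dual Pomeron with unitarity and the absence of ghosts in the dual resonance model}, Phys. Lett. B 40 (1972).
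\bibitem{HM} J.~Harvey, G.~Moore, \emph{On the algebras of BPS states}, Comm. Math. Phys. 197 (1998).
\bibitem{vIOP} J.-W.~van Ittersum, G.~Oberdieck, A.~Pixton, \emph{Gromov-Witten theory of K3 surfaces and a Kaneko-Zagier equation for Jacobi forms}, Selecta Math. 27 (2021).
\bibitem{Joy} D.~Joyce, \emph{Ringel-Hall style vertex algebra and Lie algebra structures on the homology of moduli spaces}, preprint, 2018.
\bibitem{KL} Y.-H.~Kiem, J.~Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).
\bibitem{Lehn} M.~Lehn, \emph{Chern classes of tautological sheaves on Hilbert schemes of points on surfaces}, Invent. Math. 136 (1999).
\bibitem{LW} J.~Li, B.~Wu, \emph{Good degeneration of Quot-schemes and coherent systems}, Comm. Anal. Geom. 23 (2015).
\bibitem{LV} G.~Lion, M.~Vergne, \emph{The Weil representation, Maslov index and theta series}, Birkh\"auser, 1980.
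\bibitem{MSV} F.~Malikov, V.~Schechtman, A.~Vaintrob, \emph{Chiral de Rham complex}, Comm. Math. Phys. 204 (1999).
\bibitem{Mar} E.~Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002).
\bibitem{MO} D.~Maulik, A.~Oblomkov, \emph{Donaldson-Thomas theory of $\mathcal A_n\times\p^1$}, Compos. Math. 145 (2009).
\bibitem{MPT} D.~Maulik, R.~Pandharipande, R.~Thomas, \emph{Curves on K3 surfaces and modular forms}, J. Topol. 3 (2010).
\bibitem{Nik} V.~Nikulin, \emph{Finite automorphism groups of K\"ahler K3 surfaces}, Trans. Moscow Math. Soc. 38 (1980).
\bibitem{Ob} G.~Oberdieck, \emph{Multiple cover formulas for K3 geometries, wall-crossing, and Quot schemes}, arXiv:2111.11239.
\bibitem{OP} G.~Oberdieck, R.~Pandharipande, \emph{Curve counting on $K3\times E$, the Igusa cusp form $\chi_{10}$, and descendent integration}, in: K3 surfaces and their moduli, Progr. Math. 315 (2016).
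\bibitem{OP2} G.~Oberdieck, R.~Pandharipande, \emph{The multiple cover formula for K3 and abelian surfaces}, arXiv:2605.30008.
\bibitem{OPix} G.~Oberdieck, A.~Pixton, \emph{Holomorphic anomaly equations and the Igusa cusp form conjecture}, Invent. Math. 213 (2018).
\bibitem{OS} G.~Oberdieck, J.~Shen, \emph{Curve counting on elliptic Calabi-Yau threefolds via derived categories}, J. Eur. Math. Soc. 22 (2020).
\bibitem{PT} R.~Pandharipande, R.~Thomas, \emph{The Katz-Klemm-Vafa conjecture for K3 surfaces}, Forum Math. Pi 4 (2016).
\bibitem{Sie} B.~Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in: Frobenius manifolds, Vieweg, 2004.
\bibitem{Zhou} Z.~Zhou, \emph{Relative orbifold Donaldson-Thomas theory and the degeneration formula}, Algebr. Geom. 5 (2018).
\end{thebibliography}

\end{document}
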